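\documentclass[letterpaper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathscr A}
\newcommand{\B}{\mathscr B}
\newcommand{\M}{\mathsf M}
\newcommand{\N}{\mathsf N}
\newcommand{\OM}{\mathcal M}
\newcommand{\Sal}{\mathcal S}
\newcommand{\Real}{\operatorname{Real}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Homotopy types and realizability]{Homotopy types of arrangement complements detect realizability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Orlik--Solomon algebra of a matroid determines whether the matroid is realizable over a given infinite field, and determines its complex realization space up to stable birational equivalence. Hence the Salvetti complex of an oriented matroid has the cohomology ring of an arrangement complement if and only if the underlying matroid is realizable over $\C$. For a rigid arrangement of at least six lines, every matroid with the same Orlik--Solomon algebra has a realization with an isomorphic complement. In the other direction, the maximal minors of a complex arrangement, rounded to $\{0,\pm1,\pm i\}$, determine the $S^1$-equivariant homotopy type of its complement.

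We also show that if the matroid underlying a rank-three oriented matroid is not realizable over $\C$, then the fundamental group of the Salvetti complex is not commensurable with the fundamental group of any smooth quasi-projective variety.
\end{abstract}

\maketitle

\section{Introduction}

Let $\A$ be a finite set of linear hyperplanes in $\C^r$, with complement $M(\A)$. The linear dependencies among the defining forms make up a matroid. By a theorem of Orlik and Solomon, this matroid determines the cohomology ring of $M(\A)$ \cite{OT}. Much of the homotopy theory of arrangements asks how closely the matroid and the space are tied.

Neither determines the other. Rybnikov found two realizations of one matroid with different fundamental groups \cite{Ry}. Eschenbrenner and Falk found arbitrarily large families of matroids with the same Orlik--Solomon algebra and different Tutte polynomials \cite{EF}. The usual tool for extracting information from the algebra is the resonance variety, introduced in \cite{Fa} and surveyed in \cite{Su}.

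Every oriented matroid $\OM$ has a Salvetti complex $|\Sal(\OM)|$, whose cohomology is the Orlik--Solomon algebra of the underlying matroid \cite{GR,BZ}. When $\OM$ comes from a real arrangement, this complex is a model of the complexified complement \cite{Sa}. Delucchi and Falk \cite{DF} gave a version of it with a free action of $\Z_4\subset\C^*$. They also proved that the group of the non-Pappus oriented matroid is not an arrangement group, by rebuilding that nine-point matroid from its resonance variety. Such a reconstruction is impossible in general, in view of \cite{EF}. This leaves open which non-realizable matroids give new homotopy types.

We prove that all of them do. Rather than the matroid, we recover its realizations. The degree-one classes of an arrangement complement are logarithmic forms, and their values at a general point realize every matroid with the same Orlik--Solomon algebra. After recalling the necessary facts in Section~\ref{sec:prelim}, we
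\begin{itemize}
\item attach to each complex arrangement a chirotope with values in $\Z_4\cup\{0\}$, and prove that it determines the $S^1$-equivariant homotopy type of the complement (Theorem~\ref{thm:phase} and Corollary~\ref{cor:z4});
\item prove that matroids with isomorphic Orlik--Solomon algebras are realizable over the same infinite fields and have stably birational realization spaces (Theorems~\ref{thm:real} and~\ref{thm:space});
\item prove that for a rigid arrangement whose dual points lie on no quadric, any matroid with the same algebra has a realization with the same complement, as an algebraic variety (Theorem~\ref{thm:torelli}).
\end{itemize}
The first of these extends to all complex arrangements the consequence of Salvetti's theorem that, for a real arrangement, the signs of the minors determine the homotopy type. The model of Bj\"orner and Ziegler \cite{BZ} uses instead the oriented matroid of the real and imaginary parts of the defining forms.

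The last section concerns fundamental groups. If the rank-three truncation of the underlying matroid is not realizable over $\C$, then $\pi_1(|\Sal(\OM)|)$ is not the fundamental group of any smooth quasi-projective variety (Corollary~\ref{cor:group}). When $\OM$ has rank three, the same holds for all its subgroups of finite index (Theorem~\ref{thm:virtual}). Thus every incidence theorem of the complex projective plane is a restriction on quasi-projective groups. Restrictions coming from resonance were found by Dimca, Papadima and Suciu \cite{DPS}. Kapovich and Millson \cite{KM} used configurations of lines in a different way, to produce Artin groups whose representation varieties are too singular.

We do not prove a converse for groups. Our obstruction depends only on the underlying matroid, and we do not decide which orientations of a realizable matroid have quasi-projective groups.

\section{Orlik--Solomon algebras and logarithmic forms}\label{sec:prelim}

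All matroids and oriented matroids are simple, and arrangements are central and essential. We refer to \cite{OT,BLSWZ} for background.

\begin{definition}
Let $\M$ be a matroid of rank $r$ on a set $E$ of size $n$, and let $K$ be a field. Regard the elements of $E$ as the generators of an exterior algebra over $K$. Write $e_S$ for the product of the elements of $S\subseteq E$, and let $\partial$ be the graded derivation sending each generator to $1$. The \emph{Orlik--Solomon algebra} $A_K(\M)$ is the quotient by the ideal generated by the elements $\partial e_C$, for all circuits $C$.
\end{definition}

\begin{remark}\label{rem:os}
The monomial $e_S$ is nonzero in $A_K(\M)$ if and only if $S$ is independent. The Hilbert series of $A_K(\M)$ determines $n$ and $r$. It also determines Crapo's invariant $\beta(\M)$, which for $n\ge2$ is nonzero exactly when $\M$ is connected \cite{Cr}. Isomorphisms of these algebras are always understood to be graded.
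\end{remark}

\begin{definition}
A \emph{realization} of $\M$ over $K$ is a family $\alpha=(\alpha_e)_{e\in E}$ of linear forms on $K^r$ whose independent subfamilies correspond to the independent sets of $\M$. The variety of all complex realizations is denoted $\Real(\M)$.
\end{definition}

\begin{lemma}[See Theorem 3.126 in \cite{OT}]\label{lem:forms}
If $\alpha$ realizes $\M$ over $K$, then $e\mapsto d\alpha_e/\alpha_e$ embeds $A_K(\M)$ in the algebra of rational differential forms on $K^r$.
\end{lemma}

We will also need the following standard facts of Hodge theory.

\begin{lemma}[See \cite{De} and Chapters 3--5 of \cite{PS}]\label{lem:hodge}
Let $X$ be a smooth connected complex quasi-projective variety, with a normal crossing compactification.
\begin{itemize}
\item[(a)] The spaces $H^p(X,\Q)$ carry functorial mixed Hodge structures, and the cup product is a morphism of these.
\item[(b)] Global logarithmic $p$-forms are closed, and they map isomorphically onto $F^pH^p(X,\C)$.
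\item[(c)] Deligne's bigrading $\bigoplus I^{p,q}$ of a mixed Hodge structure is compatible with morphisms and tensor products. For $H^1(X)$ we have
\[
H^1(X,\C)=F^1\oplus I^{0,1},\qquad F^1=I^{1,1}\oplus I^{1,0},\qquad I^{0,1}=\overline{I^{1,0}}.
\]
\end{itemize}
\end{lemma}

\section{Phases of minors}

In this section an arrangement $\A$ is given by a complex $r\times n$ matrix $A$ of rank $r$, with maximal minors $p_B$. We identify $M(\A)$ with the set of vectors in the row space of $A$ that have no zero coordinate. The circle $S^1$ acts by scalar multiplication.

\begin{definition}
Two arrangements $\A$ and $\A'$ are \emph{aligned} if they have the same matroid and the numbers $p_B\overline{p'_B}$, for all bases $B$, lie in one open half-plane bounded by a line through $0$.
\end{definition}

The next proof is a complex version of an argument used for real matrices in \cite{CGS,MR}.

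\begin{lemma}\label{lem:gordan}
If $\A$ and $\A'$ are aligned, then for every $v\in M(\A)$ there is $v'\in M(\A')$ with $\re(v'_e/v_e)>0$ for all $e$.
\end{lemma}

\begin{proof}
Suppose not. As $v'$ ranges over the row space of $A'$, the vectors $(\re(v'_e/v_e))_e$ form a subspace of $\R^n$ containing no strictly positive vector. By Gordan's theorem this subspace is orthogonal to a nonzero vector $t$ with nonnegative entries. Apply this to $v'$ and to $iv'$, and conjugate. With $d_e=t_e/|v_e|^2$ we obtain
\begin{equation}\label{eq:orth}
\sum_e d_e\,v_e\,\overline{v'_e}=0\qquad\text{for all $v'$ in the row space of $A'$.}
\end{equation}

Let $S$ be the support of $t$, and let $s$ be its rank in the matroid. Choose $s\times|S|$ matrices $A_S$ and $A'_S$ whose row spaces are the projections to $\C^S$ of the row spaces of $A$ and $A'$. Call their maximal minors $q_B$ and $q'_B$. Fix a set $B_0$ of $r-s$ elements such that $S\cup B_0$ has rank $r$. There are nonzero constants $c,c'$ with $q_B=\pm c\,p_{B\cup B_0}$ and $q'_B=\pm c'p'_{B\cup B_0}$, the two signs being equal. So the numbers $q_B\overline{q'_B}$, for bases $B$ of $S$, lie in an open half-plane bounded by a line through $0$.

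Let $D$ be the diagonal matrix with the positive entries $d_e$, $e\in S$. The Cauchy--Binet formula gives
\[
\det\bigl(A_S\,D\,(A'_S)^*\bigr)=\sum_B q_B\overline{q'_B}\prod_{e\in B}d_e\neq0 .
\]
But $v|_S=yA_S$ for some $y\ne0$, and \eqref{eq:orth} says that $yA_SD(A'_S)^*=0$. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:phase}
Aligned arrangements have $S^1$-equivariantly homotopy equivalent complements. Their Milnor fibers are homotopy equivalent by a map that commutes with the monodromy.
\end{theorem}

\begin{proof}
Consider the open, $S^1$-invariant set
\[
J=\{(v,v')\in M(\A)\times M(\A')\mid \re(v'_e/v_e)>0\text{ for all }e\}.
\]
The fibers of $J\to M(\A)$ are convex, and they are nonempty by Lemma~\ref{lem:gordan}. Patching constant local sections with a partition of unity gives a section $v\mapsto(v,s_0(v))$. The average $s(v)=\int_{S^1}z^{-1}s_0(zv)\,dz$, taken with respect to Haar measure, defines an equivariant section. The straight-line homotopy in the fibers retracts $J$ equivariantly onto its image.

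Since $\re(z)>0$ if and only if $\re(1/z)>0$, the same argument applies to $J\to M(\A')$. Therefore $s\colon M(\A)\to M(\A')$ is an equivariant homotopy equivalence.

Using the principal logarithm, put
\[
h(v)=\exp\Bigl(-\frac1n\sum_e\log\frac{s(v)_e}{v_e}\Bigr)\,s(v).
\]
Then $h$ is equivariant, is homotopic to $s$, and satisfies $\prod_e h(v)_e=\prod_e v_e$. So it is a map of Milnor fibrations over $\C^*$, and it restricts to a homotopy equivalence of the fibers. It commutes with the monodromy, which is multiplication by $\exp(2\pi i/n)$.
\end{proof}

\begin{definition}
The \emph{$\Z_4$-chirotope} of $\A$ assigns to an ordered $r$-tuple $B$ the value $0$ if $p_B=0$, and the value $i^k$ if $-\pi/4<\arg(i^{-k}p_B)\le\pi/4$. It is alternating, and for a real matrix it is the usual chirotope.
\end{definition}

\begin{corollary}\label{cor:z4}
The $\Z_4$-chirotope of $\A$ determines the $S^1$-equivariant homotopy type of $M(\A)$. In particular so does the complex matroid $B\mapsto p_B/|p_B|$ of \cite{AD}.
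\end{corollary}

\begin{proof}
If the $\Z_4$-chirotopes agree, then $\re(p_B\overline{p'_B})>0$ for every basis $B$.
\end{proof}

\begin{remark}
In contrast with Randell's isotopy theorem \cite{Ra}, no path of realizations is required. The half-plane must be open: for two real realizations of a matroid all the numbers $p_B\overline{p'_B}$ are real, yet the fundamental groups can differ \cite{AGV}.
\end{remark}

\section{Recovering realizations}

\begin{definition}
Let $A$ be a graded $K$-algebra generated in degree one, with top degree $r$. Let $Y(A)$ be the variety of linear maps $A^1\to(K^r)^*$ that extend to algebra homomorphisms $A\to\bigwedge(K^r)^*$.

A realization $\alpha$ of $\M$ is \emph{pointed} if there is $x\in K^r$ with $\alpha_e(x)=1$ for all $e$. Let $R(\M)$ be the set of pointed realizations. Any realization $\alpha$, together with a point $x$ of its complement, gives the pointed realization $\alpha^x=(\alpha_e/\alpha_e(x))_e$.
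\end{definition}

\begin{remark}\label{rem:eval}
We regard a family $(\alpha_e)$ as the linear map $e\mapsto\alpha_e$ on $A^1_K(\M)$. Then $\alpha^x$ sends a class $u$ to the value at $x$ of the logarithmic form that represents $u$.
\end{remark}

\begin{lemma}\label{lem:open}
$R(\M)$ is a Zariski open subset of $Y(A_K(\M))$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a realization, and let $C=\{e_0,\dots,e_k\}$ be a circuit, with $\alpha_{e_0}=\sum_{j\ge1}c_j\alpha_{e_j}$. The element $\partial e_C=(e_1-e_0)\cdots(e_k-e_0)$ is sent to
\[
\Bigl(1-\sum_j c_j\Bigr)\,\alpha_{e_1}\wedge\dots\wedge\alpha_{e_k}.
\]
The dependencies supported on circuits span all dependencies. So $\alpha$ lies in $Y(A_K(\M))$ exactly when every dependency among the $\alpha_e$ has coefficient sum zero, that is, when $\alpha$ is pointed.

Every point of $Y(A_K(\M))$ kills $e_S$ for dependent $S$. Hence it is a realization if and only if it sends each $e_B$, with $B$ a basis, to a nonzero element. This is an open condition.
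\end{proof}

\begin{theorem}\label{thm:real}
Let $K$ be an infinite field and $\varphi\colon A_K(\N)\to A_K(\M)$ an isomorphism. If $\alpha$ realizes $\M$ over $K$, then $\alpha^x\circ\varphi\in R(\N)$ for all $x$ in a nonempty Zariski open subset of $K^r$. Hence $\M$ is realizable over $K$ if and only if $\N$ is.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:open}, $\alpha^x\circ\varphi$ lies in $Y(A_K(\N))$. Let $B$ be a basis of $\N$. Then $\varphi(e_B)\neq0$, so by Lemma~\ref{lem:forms} it is a nonzero rational $r$-form. Its value at $x$ is the image of $e_B$ under $\alpha^x\circ\varphi$. It suffices to choose $x$ in the complement and outside the zero sets of these finitely many forms.
\end{proof}

\begin{corollary}\label{cor:sal}
Let $\OM$ be an oriented matroid and $K$ a subfield of $\C$. The rational cohomology ring of $|\Sal(\OM)|$ is that of the complement of an arrangement defined over $K$ if and only if the matroid underlying $\OM$ is realizable over $K$.
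\end{corollary}

\begin{proof}
Both rings are Orlik--Solomon algebras. Extend scalars to $K$ and apply Theorem~\ref{thm:real}.
\end{proof}

\begin{remark}
The V\'amos matroid is orientable and not realizable \cite{BLSWZ}. So its Salvetti complexes are not homotopy equivalent to arrangement complements. It has no three-point lines, and degree-one resonance gives no information about it.
\end{remark}

\begin{theorem}\label{thm:space}
Suppose that $A_\C(\M)\cong A_\C(\N)$. Then there is a bijection between the irreducible components of $\Real(\M)$ and those of $\Real(\N)$, under which corresponding components have the same dimension and are stably birational. The two spaces also have the same number of connected components.
\end{theorem}

\begin{proof}
The pairs $(\alpha,x)$ with $x$ in the complement of $\alpha$ form an open subset of $\Real(\M)\times\C^r$. Its fibers over $\Real(\M)$ are nonempty and irreducible. The map $(\alpha,x)\mapsto(\alpha^x,(\alpha_e(x))_e)$ identifies this subset with $R(\M)\times(\C^*)^n$. It is therefore enough to compare $R(\M)$ with $R(\N)$.

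By Lemma~\ref{lem:open} these are open subsets of the same variety $Y$. Let $O$ be their intersection, and let $R_0$ be an irreducible component of $R(\M)$. The realizations $\alpha^x$ with $\alpha\in R_0$ form an irreducible subset of $R(\M)$ that contains $R_0$, so they all lie in $R_0$. By Theorem~\ref{thm:real}, $R_0$ meets $O$. Thus $O$ is dense in $R(\M)$, and by symmetry it is dense in $R(\N)$. This proves the first claim.

Let $Z\subseteq R(\M)\times\C^r$ be the open set of pairs for which $\alpha^x$ is defined and lies in $O$. The projection $Z\to R(\M)$ is open, with nonempty connected fibers. So $Z$ and $R(\M)$ have the same number of connected components. The map $(\alpha,x)\mapsto\alpha^x$ sends $Z$ onto $O$, so $O$ has at most that many components. Being dense in $R(\M)$, it has at least that many. The same holds with $\N$ in place of $\M$.
\end{proof}

When there are no moduli, the variety $Y$ gives back the complement itself. Write $P(\A)=M(\A)/\C^*$ for the projective complement, so that $M(\A)\cong\C^*\times P(\A)$.

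\begin{definition}
An arrangement given by $\alpha\in\Real(\M)$ is \emph{rigid} if the orbit of $\alpha$ under coordinate changes and rescalings of the forms is open in $\Real(\M)$.
\end{definition}

\begin{theorem}\label{thm:torelli}
Let $\A$ be a rigid arrangement of rank $r\ge3$ with matroid $\M$. Assume that no quadric in the dual projective space contains all the points $[\alpha_e]$. If $A_\C(\N)\cong A_\C(\M)$, then $\N$ has a realization $\B$ such that $P(\B)$ and $P(\A)$ are isomorphic algebraic varieties.
\end{theorem}

\begin{proof}
Identify the two algebras, and call the result $A$. The matroid $\M$ is connected, since otherwise the points $[\alpha_e]$ would lie on two hyperplanes. By Remark~\ref{rem:os}, $\N$ is connected too.

\smallskip\noindent
\emph{Step 1: a birational map.} Consider the map $\gamma_\A$ from $P(\A)$ to a Grassmannian of subspaces of $A^1$ given by $\gamma_\A(x)=\ker\alpha^x$. Because $\M$ is connected, the only linear maps preserving every line $\C\alpha_e$ are scalars. Hence $\gamma_\A$ is injective.

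The pointed realizations in the orbit of $\alpha$ are those obtained from some $\alpha^x$ by a coordinate change. By rigidity they form an open subset of $Y(A)$. So the image of $\gamma_\A$ is open in the set of kernels of surjective members of $Y(A)$.

By Theorem~\ref{thm:real}, some $\alpha^x$ is a pointed realization $\beta$ of $\N$. Let $\B$ be the corresponding arrangement. The map $\gamma_\B$ is also injective, and its image meets that of $\gamma_\A$. Both images are irreducible of dimension $r-1$, so they have the same closure. Therefore $\psi=\gamma_\B^{-1}\circ\gamma_\A$ is a birational map $P(\A)\dashrightarrow P(\B)$.

Let $V\subset A^1$ be the kernel of $\partial$ for $\M$. It consists of the classes whose forms descend to $P(\A)$, and it contains every $\gamma_\A(x)$. A dependency $\sum c_e\alpha_e=0$ supported on a circuit gives $\sum c_e\alpha_e(x)\,e\in\gamma_\A(x)$. As $x$ varies in a dense open set, these vectors span all the vectors of coordinate sum zero supported on that circuit. Since $\M$ is connected, the spaces $\gamma_\A(x)$ span $V$. The same description holds for $\N$, so $V$ is also the kernel of $\partial$ for $\N$.

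\smallskip\noindent
\emph{Step 2: the logarithmic forms agree.} For $u\in A^1$, let $\theta_u$ and $\theta'_u$ be the forms representing $u$ on $M(\A)$ and $M(\B)$. Lift $\psi$ to a rational map $\Psi\colon\C^r\dashrightarrow\C^r$. At a general point $x$, the covector $\Psi^*\theta'_u$ vanishes whenever $\theta_u$ does. So there is a rational $\C^r$-valued $1$-form $\sigma$ with
\[
\Psi^*\theta'_e=\frac{\alpha_e(\sigma)}{\alpha_e(x)}\qquad\text{for all elements $e$ of $\M$.}
\]
These forms are closed. This means that the identity
\begin{equation}\label{eq:closed}
\ell(x)\,\ell(d\sigma)=\ell(dx)\wedge\ell(\sigma)
\end{equation}
holds for $\ell=\alpha_e$. At a fixed point $x$, both sides are quadratic in $\ell$. By our assumption on quadrics, \eqref{eq:closed} holds for every linear form $\ell$.

If $\ell(x)=0$, it follows that $\ell(\sigma)$ is a multiple of $\ell(dx)$ at $x$. Both depend linearly on $\ell$, so the multiplier $\lambda(x)$ does not depend on $\ell$. For $u\in V$, the linear form $\alpha^x(u)$ vanishes at $x$. Hence $\Psi^*\theta'_u=\lambda\theta_u$ for all $u\in V$.

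Differentiating gives $d\lambda\wedge\theta_u=0$. The covectors $\theta_u(x)$ with $u\in V$ span a space of dimension $r-1\ge2$, so $\lambda$ is constant. It is nonzero because $\psi$ is birational.

\smallskip\noindent
\emph{Step 3: conclusion.} Identify the function fields by $\psi$, and let $f$ be a ratio of two defining forms of $\B$. By Step 2, $df/f$ is regular on $P(\A)$, so $f$ is a unit on $P(\A)$. The same holds with $\A$ and $\B$ exchanged. Such ratios generate the two coordinate rings, so $\psi$ is an isomorphism.
\end{proof}

\begin{corollary}
The conclusion of Theorem~\ref{thm:torelli} holds for every rigid arrangement of at least six lines in $\mathbb{CP}^2$.
\end{corollary}

\begin{proof}
Six or more points spanning the plane and lying on a conic, smooth or reducible, move in a family of dimension at least nine with constant matroid. Since $\dim\mathrm{PGL}_3=8$, such a configuration is not rigid.
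\end{proof}

\section{Groups that are not quasi-projective}

A group is \emph{quasi-projective} if it is the fundamental group of a smooth connected complex quasi-projective variety. Lemma~\ref{lem:forms} fails for such a variety in general, because $H^1$ may contain classes that are not represented by logarithmic forms. We will show that such classes do not affect realizability.

Fix a matroid $\M$ of rank at least three. By a \emph{line} we mean a rank-two flat with at least three elements. Let $U=A^1_\Q(\M)=\Q^E$. For a line $L$, let $V_L\subset U$ be the space of vectors supported on $L$ with coordinate sum zero. The kernel of the product $\bigwedge^2U\to A^2_\Q(\M)$ is
\[
I=\bigoplus_L\textstyle\bigwedge^2V_L .
\]
Three distinct elements $a,b,c$ lie on a line if and only if $(b-a)\wedge(c-a)\in I$.

The first lemma is the case of local components of the separability property established in \cite{AFRS}. We include the short proof.

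\begin{lemma}\label{lem:sep}
For every line $L$ we have $(V_L\wedge U)\cap I=\bigwedge^2V_L$. Consequently:
\begin{itemize}
\item[(a)] if $0\ne v\in V_L$ and $y\wedge v\in I$, then $y\in V_L$;
\item[(b)] if an endomorphism $D$ of $U$, extended as a derivation, preserves $I$, then $D(V_L)\subseteq V_L$.
\end{itemize}
The same holds after extending scalars to $\C$.
\end{lemma}

\begin{proof}
Let $\omega=\sum\omega_{L'}$ lie in the intersection, with $\omega_{L'}\in\bigwedge^2V_{L'}$. Different lines involve disjoint sets of monomials $a\wedge b$, and every monomial of $\omega$ has a factor in $L$. So for $L'\neq L$ either $\omega_{L'}=0$, or $\omega_{L'}=a\wedge y$ with $\{a\}=L\cap L'$. In the second case $0=\partial\omega_{L'}=y-(\partial y)a$, and again $\omega_{L'}=0$.

Part (a) is immediate. For (b), take independent $v,w\in V_L$. Then $Dv\wedge w+v\wedge Dw\in\bigwedge^2V_L$, which forces $Dv,Dw\in V_L$.
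\end{proof}

\begin{definition}
A \emph{polygon} is a sequence of $k\ge3$ distinct lines $L_1,\dots,L_k$, indexed modulo $k$, such that $L_i\cap L_{i+1}=\{a_i\}$, the $a_i$ are distinct, and no other two of the lines meet. Its \emph{sides} are the vectors $a_i-a_{i-1}\in V_{L_i}$. Let $V_L^0\subseteq V_L$ be the span of the sides lying in $V_L$, over all polygons. Put $U_0=\sum_LV^0_L$.
\end{definition}

\begin{lemma}\label{lem:polygon}
\begin{itemize}
\item[(a)] For a polygon, $V_{L_1}\cap(V_{L_2}+\dots+V_{L_k})=\Q\,(a_1-a_k)$.
\item[(b)] If $\sum_Lu_L=0$ with $u_L\in V_L$, then $u_L\in V_L^0$ for all $L$.
\end{itemize}
\end{lemma}

\begin{proof}
The sum in (a) consists of the vectors of coordinate sum zero supported on $L_2\cup\dots\cup L_k$. This union meets $L_1$ in $\{a_1,a_k\}$, which proves (a).

The relations in (b) are the rational $1$-cycles of the incidence graph of points and lines. They are spanned by simple cycles. A simple cycle that is not a polygon has two non-consecutive lines that meet. Cutting through their common point writes it as a sum of two shorter closed walks. By induction on length, the polygons span all cycles.
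\end{proof}

\begin{lemma}\label{lem:extend}
Let $X$ be a smooth connected quasi-projective variety, and let $U\subseteq H^1(X,\Q)$ be an embedding such that the kernel of the cup product on $\bigwedge^2U$ is $I$. If $U_0\subseteq F^1H^1(X,\C)$, then the rank-three truncation of $\M$ is realizable over $\C$.
\end{lemma}

\begin{proof}
Let $U'\subseteq U$ be a subspace, and $\Omega$ a vector space over an extension field $K$ of $\C$. Call a $\Q$-linear map $\theta\colon U'\to\Omega$ \emph{good} if
\begin{itemize}
\item[(i)] $\theta$ is injective;
\item[(ii)] each $\theta(V_L\cap U')$ spans a $K$-space of dimension at most one;
\item[(iii)] the kernel of $\bigwedge^2_\Q U'\to\bigwedge^2_K\Omega$ is contained in $I$.
\end{itemize}

Start with $K=\C(X)$, and let $\Omega$ be the space of rational $1$-forms. Let $\theta$ send a class in $U_0$ to the logarithmic form that represents it. By Lemma~\ref{lem:hodge}(b), a logarithmic $2$-form vanishes if and only if its class does. So $\theta$ is good.

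Choose complements $V_L=V^0_L\oplus W_L$. By Lemma~\ref{lem:polygon}(b) the sum $U_0+\sum W_L$ is direct, and we write $U=U_0\oplus\bigoplus_LW_L\oplus W$. Fix bases of $W$ and of the spaces $W_L$. We adjoin their elements $u$ to the domain $U'$ one at a time. By directness, adjoining $u\in W_L$ changes $V_{L'}\cap U'$ only for $L'=L$, and adjoining $u\in W$ changes none of these spaces.

Suppose first that $u\in W_L$ and that $V_L\cap U'$ contains some $v\ne0$. Adjoin an indeterminate $t$ to $K$, and put $\theta(u)=t\,\theta(v)$. Conditions (i) and (ii) persist. Let $\omega+y\wedge u$ map to zero, where $\omega\in\bigwedge^2U'$ and $y\in U'$. Comparing coefficients of $t$ gives $\omega\in I$ and $y\wedge v\in I$. By Lemma~\ref{lem:sep}(a) we have $y\in V_L$, so $y\wedge u\in I$. Thus (iii) persists.

In all other cases, enlarge $\Omega$ by one basis vector and send $u$ to it. Again (i) and (ii) persist. If $\omega+y\wedge u$ maps to zero, then $y=0$ and $\omega\in I$.

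We end with a good map on all of $U$. The points $\theta(e)$, $e\in E$, are distinct. By (ii) and (iii), three of them are affinely collinear exactly when they lie on a line of $\M$. A general projection to an affine plane realizes the truncation over $K$. By the Nullstellensatz it is then realizable over $\C$.
\end{proof}

Deducing Hodge-theoretic constraints from subspaces defined by the cup product is an idea familiar from Voisin's work \cite{Vo}.

\begin{theorem}\label{thm:cup}
The following are equivalent.
\begin{itemize}
\item[(1)] There are a smooth connected quasi-projective variety $X$ and an isomorphism $H^1(X,\Q)\cong U$ that carries the kernel of the cup product to $I$.
\item[(2)] The rank-three truncation of $\M$ is realizable over $\C$.
\end{itemize}
\end{theorem}

\begin{proof}
If (2) holds, take for $X$ the complement of a realization of the truncation.

Assume (1). Let $D$ be the projection of $U\otimes\C$ onto $I^{0,1}$ along $F^1$. As a derivation, $D$ acts by a scalar on each piece of Deligne's bigrading of $\bigwedge^2U\otimes\C$. The subspace $I$ is a mixed Hodge substructure, so $D$ preserves $I\otimes\C$.

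By Lemma~\ref{lem:sep}(b), $D$ preserves every $V_L\otimes\C$. By Lemma~\ref{lem:polygon}(a), every side $v$ of a polygon is then an eigenvector of $D$. Since $v$ is real and $I^{0,1}\cap\overline{I^{0,1}}=0$, it cannot lie in $I^{0,1}$. Hence $v\in F^1$. So $U_0\subseteq F^1$, and Lemma~\ref{lem:extend} applies.
\end{proof}

\begin{corollary}\label{cor:group}
Let $\OM$ be an oriented matroid with underlying matroid $\M$. If $\pi_1(|\Sal(\OM)|)$ is quasi-projective, then the rank-three truncation of $\M$ is realizable over $\C$.
\end{corollary}

\begin{proof}
For a connected complex $X$, the map $H^p(\pi_1(X),\Q)\to H^p(X,\Q)$ is bijective for $p=1$ and injective for $p=2$. So the kernel of the cup product on $H^1$ depends only on $\pi_1(X)$. Now apply Theorem~\ref{thm:cup}.
\end{proof}

We close by passing to subgroups of finite index. From now on $\OM$ has rank three, and $G=\pi_1(|\Sal(\OM)|)$. Recall that $\Sal(\OM)$ is the poset of pairs $(F,T)$, where $T$ is a tope and $F\le T$ is a covector.

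For a line $L$, restriction of sign vectors induces $\rho_L\colon G\to G_L$, where $G_L=\pi_1(|\Sal(\OM|_L)|)$. The group $G_L$ is the product of an infinite cyclic center and a free group $\Phi_L$ of rank $|L|-1$. Let $\pi_L\colon G\to\Phi_L$ be the resulting map. It identifies $H^1(\Phi_L,\Q)$ with $V_L$.

\begin{lemma}\label{lem:local}
\begin{itemize}
\item[(a)] The map $\pi_L$ is surjective. There is a subgroup $K_L\le G$ that is sent onto $[\Phi_L,\Phi_L]$ by $\pi_L$ and is killed by $\pi_{L'}$ for all $L'\ne L$.
\item[(b)] The kernel of $\pi_L$ is finitely generated.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a covector $Z$ with zero set $L$. Extending sign vectors on $L$ by the entries of $Z$ is a poset map $\Sal(\OM|_L)\to\Sal(\OM)$, and it induces a section $s_L$ of $\rho_L$. If $L'\neq L$, the composite of this poset map with restriction to $L'$ factors through the Salvetti poset of $L\cap L'$. The latter is a point or a circle. So $K_L=s_L([G_L,G_L])$ satisfies (a).

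For (b) it is enough to show that $\ker\rho_L$ is finitely generated. In a pseudoline representation, $L$ corresponds to a vertex. By Levi's enlargement lemma \cite[\S6.3]{BLSWZ}, we can add pseudolines through this vertex until it is joined to all other vertices. We obtain an extension $\OM^+$, with group $G^+$, in which $L$ spans a modular flat $L^+$ of corank one.

M\"ucksch \cite{Mu} proved that restriction to a modular flat of corank one is a poset quasi-fibration of Salvetti posets. Its homotopy fiber therefore has the homotopy type of a finite complex. Hence $N^+=\ker\rho_{L^+}$ is finitely generated.

Restriction to $E$ induces $\rho\colon G^+\to G$. This map is surjective, because every edge of the Salvetti complex of $\OM$ lifts, and the topes over a given tope form a connected subgraph of the tope graph. Choose the covector for $L^+$ so that it restricts to $Z$. Then $\rho$ sends $N^+$ into $\ker\rho_L$, and sends the image of $s_{L^+}$ into the image of $s_L$. It follows that $G=\rho(N^+)\,s_L(G_L)$, and so $\ker\rho_L=\rho(N^+)$.
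\end{proof}

The next lemma is due to Catanese \cite{Ca}. We recall how it follows from Arapura's theorem \cite{Ar}. That theorem says that a positive-dimensional component of $\{\chi\mid H^1(X,\C_\chi)\neq0\}$ containing the trivial character has the form $f^*H^1(C,\C^*)$. Here $f\colon X\to C$ is a surjective morphism to a smooth curve, with connected general fiber.

\begin{lemma}\label{lem:pencil}
Let $X$ be smooth and quasi-projective. Suppose $\pi_1(X)$ maps onto a non-abelian free group $\Phi$ with finitely generated kernel. Then $H^1(\Phi,\Q)$ is a mixed Hodge substructure of $H^1(X,\Q)$.
\end{lemma}

\begin{proof}
Every character of $\Phi$ has nonzero first cohomology. So $H^1(\Phi,\Q)\subseteq f^*H^1(C,\Q)$ for some $f$ as above.

The image in $\Phi$ of the fundamental group of a general fiber is finitely generated, normal, and contained in $[\Phi,\Phi]$. It is therefore trivial. Hence the map to $\Phi$ is induced by a map from $\pi_1(C_0)$, where $C_0\subseteq C$ is a Zariski open set over which $f$ is a fiber bundle. Small loops around the points of $C\setminus C_0$ have images of finite order, so the map factors through $\pi_1(C)$.

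The kernel of $\pi_1(C)\to\Phi$ is a finitely generated normal subgroup of infinite index in a non-abelian free or surface group. So it is trivial, and $H^1(\Phi,\Q)=f^*H^1(C,\Q)$.
\end{proof}

\begin{theorem}\label{thm:virtual}
Let $\OM$ be an oriented matroid of rank three whose underlying matroid is not realizable over $\C$. Then $\pi_1(|\Sal(\OM)|)$ is not commensurable with any quasi-projective group.
\end{theorem}

\begin{proof}
Finite covers of quasi-projective varieties are quasi-projective. So it suffices to rule out a subgroup $G'\le G$ of finite index with $G'=\pi_1(X)$, where $X$ is smooth and quasi-projective.

Suppose $G'$ is such a subgroup. By transfer, $H^*(G,\Q)\to H^*(G',\Q)$ is injective. Hence $U\subseteq H^1(X,\Q)$, and the kernel of the cup product on $\bigwedge^2U$ is $I$.

Put $\Phi'_L=\pi_L(G')$ and $P_L=H^1(\Phi'_L,\Q)$, so that $V_L\subseteq P_L\subseteq H^1(X,\Q)$. By Lemmas~\ref{lem:local}(b) and~\ref{lem:pencil}, each $P_L$ is a mixed Hodge substructure.

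Let $L_1,\dots,L_k$ be a polygon, and suppose that $\sum u_i=0$ with $u_i\in P_{L_i}$. We claim that $u_i\in V_{L_i}$ for all $i$. By Lemma~\ref{lem:local}(a), every $u_j$ with $j\ne i$ vanishes on $K_{L_i}\cap G'$. Hence so does $u_i$. As a homomorphism $\Phi'_{L_i}\to\Q$, the class $u_i$ thus vanishes on a subgroup of finite index in $\Phi'_{L_i}\cap[\Phi_{L_i},\Phi_{L_i}]$, and therefore on this whole group. So $u_i$ extends to $\Phi_{L_i}$, which proves the claim.

Lemma~\ref{lem:polygon}(a) now gives
\[
P_{L_1}\cap(P_{L_2}+\dots+P_{L_k})=\Q\,(a_1-a_k).
\]
This is a one-dimensional mixed Hodge substructure of $H^1(X,\Q)$, so it has type $(1,1)$ and lies in $F^1$. Thus $U_0\subseteq F^1$. By Lemma~\ref{lem:extend} the underlying matroid is realizable over $\C$, a contradiction.
\end{proof}

\end{document}
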